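\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\ngl}{\mathrm{neg}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\dtv}{d_{\rm TV}}

\title{Cutoff for the Overlapping Cycles Shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
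The overlapping cycles shuffle moves either the $m$th or the $n$th card of an $n$-card deck to the top, according to a fair coin. Blumberg, Morris and Oberschelp found its mixing time up to a factor of $\log^3 n$ when $m/n$ is bounded away from $0$ and $1$. We show that for every $2\le m\le n-1$ the mixing time is $(\log n+O(1))/(2\gamma)$, where $\gamma$ is the minimum of an explicit quadratic form on a planar lattice. Thus the shuffle has cutoff, uniformly in $m$. Angel, Peres and Wilson asked whether the deck mixes within $O(\log n)$ times the relaxation time of one card. The answer is yes when $m/n$ is bounded away from $0$, and no when $m=o(\sqrt n)$.
\end{abstract}

\section{Introduction}

Fix integers $2\le m\le n-1$. A step of the overlapping cycles shuffle, introduced by Jonasson \cite{Jon}, consists of tossing a fair coin and moving one card to the top of a deck of $n$ cards: the card in position $m$ on Heads, and the card in position $n$ on Tails.

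Angel, Peres and Wilson \cite{APW} computed the relaxation time $\trel$ of a single card and found that it depends on the Diophantine properties of $m/n$. For $m=\lfloor\rho n\rfloor$ it has order $n^2$ if $\rho$ is rational, and order $n^{3/2}$ if $\rho$ is badly approximable. They asked whether the whole deck mixes in time $O(\trel\log n)$. Blumberg, Morris and Oberschelp \cite{BMO} came within two logarithms of this when $m/n$ is bounded away from $0$ and $1$. Their bound is $O(\ell_{\max}^2\log^3n)$, where $\ell_{\max}$ is the least number such that every residue modulo $2n-m+1$ can be written $a+bm$ with $a,b\in\Z$ and $|a|+|b|\sqrt n\le\ell_{\max}$.

We remove the two extra logarithms and the restriction on $m$, and we find the leading constant and a bound on the cutoff window. The constant is in general not the one predicted by $\trel$. Part of the randomness in the motion of a card is shared by all the cards, and that part does not help to mix the deck.

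The shuffle is a random walk on $S_n$ with steps $\mathsf H=(1,2,\dots,m)$ and $\mathsf T=(1,2,\dots,n)$. Cards are named by their initial positions, and $g_t(x)$ is the position of card $x$ at time $t$. If $m$ and $n$ have the same parity, the sign of $g_t$ is deterministic, and we let $\mathcal U_t$ be uniform on the coset of $A_n$ containing $g_t$. Otherwise $\mathcal U_t$ is uniform on $S_n$. The total variation distance $\dtv(t)$ between the law of $g_t$ and $\mathcal U_t$ is nonincreasing, and $\tmix$ is the first time it is at most $1/4$.

The case $m=n-1$ is the Rudvalis shuffle. Hildebrand \cite{Hil} proved the upper bound $O(n^3\log n)$, and Wilson \cite{Wil} proved the lower bound $(1-o(1))n^3\log n/(8\pi^2)$. Jiang \cite{Jia} recently proved cutoff at that time and identified the window and the profile, so our theorem is not new for this value of $m$. Among related recent results, Defant \cite{Def} proved cutoff for adjacent transpositions on a cycle, and Shang \cite{Sha} removed two logarithms from the known bound for the torus shuffle.

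Our proof borrows several ideas. Collisions of three cards come from Senda \cite{Sen} and \cite{BMO}, following Morris \cite{Mor2}. Following one card conditionally on the trajectories of others goes back to Morris \cite{Mor1} and is used in \cite{HMR,Def,OAI}. The passage from the positions of most cards to the whole permutation, through subgroups that permute disjoint blocks of cards, is a variant of the method used for the Thorp shuffle in \cite{OAI}. The lower bound uses Wilson's statistic with a rotating phase \cite{Wil}.

\section{Main Theorem}

Put $k=n-m$ and $\kappa=\min(m,k)$. Consider the lattice
\[
\mathcal L=\{(\alpha,\beta):\ \alpha\in\tfrac{\pi}{n}\Z,\ \ \beta\in m\alpha+2\pi\Z\},
\]
and for $v=(\alpha,\beta)\in\mathcal L$ define
\[
\gamma_v=\frac{(m-1)\beta^2+k(\beta-\alpha)^2+k(m-1)\alpha^2}{2n^2},
\qquad \gamma=\min_{v\ne0}\gamma_v .
\]

\begin{theorem}\label{main}
There is an absolute constant $C$ such that for every fixed $s\ge0$, as $n\to\infty$, uniformly in $2\le m\le n-1$,
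\[
\dtv\Big(\Big\lfloor\frac{\log n-s}{2\gamma}\Big\rfloor\Big)\ge1-Ce^{-s}-o(1),
\qquad
\dtv\Big(\Big\lceil\frac{\log n+s}{2\gamma}\Big\rceil\Big)\le Ce^{-s/2}+o(1).
\]
In particular $\tmix=(\log n+O(1))/(2\gamma)$, and the shuffle has cutoff.
\end{theorem}

\begin{corollary}\label{cases}
Fix $\epsilon>0$ and $\rho\in(0,1)$, and let $n\to\infty$.
\begin{enumerate}
\item[(a)] If $m\ge\epsilon n$, then $\tmix\asymp\trel\log n$. If also $m\le(1-\epsilon)n$, then $\tmix=O(\ell_{\max}^2\log n)$.
\item[(b)] Let $m=\lfloor\rho n\rfloor$. If $\rho$ is badly approximable, for instance $\rho=(\sqrt5-1)/2$, then $\tmix\asymp n^{3/2}\log n$. If $\rho$ is rational and $j$ is the least positive integer with $j\rho\in2\Z$, then
\[
\tmix\sim\frac{n^2\log n}{\pi^2j^2\rho(1-\rho)} .
\]
\item[(c)] If $m=o(\sqrt n)$, then $\tmix/(\trel\log n)\to\infty$.
\end{enumerate}
\end{corollary}

Sections \ref{single}--\ref{two} show that the shuffle quickly damps everything except a few waves indexed by $\mathcal L$, and that wave $v$ decays at rate $\gamma_v$. Section \ref{given} shows that this survives when the trajectories of most cards are revealed. Section \ref{whole} deduces that almost all the cards are mixed at the stated time, and that $O(1/\gamma)$ further steps mix the rest.

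Throughout, $n$ is large, and $c,C$ are positive constants that do not depend on $n$ or $m$. We write $\ngl$ for a \emph{negligible} quantity, meaning one that is $O(n^{-A})$ for every $A$. Vectors in $\mathbb C^n$ carry the usual inner product and basis $(\ee_x)$, and permutations act by $g\ee_x=\ee_{g(x)}$. We write $\Pi$ for the projection onto constant vectors and $g_{s,t}=g_tg_s^{-1}$. General facts that do not involve the shuffle are collected in the Appendix.

\section{Movement of a Single Card}\label{single}

Let $\xi_t=1$ if step $t$ is Tails and $\xi_t=-1$ if it is Heads. The following coordinate turns the motion of a card into a constant drift plus a martingale:
\[
y(x)=\begin{cases}x,&x\le m,\\ 2x-1,&x>m.\end{cases}
\]
Checking the cases $x<m$, $x=m$, $m<x<n$ and $x=n$ shows that a step with coin $\xi$ changes $y$, modulo $2n$, by $1$ if $x<m$, by $1+\xi m$ if $x=m$, and by $1+\xi$ if $x>m$.

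For $v=(\alpha,\beta)\in\mathcal L$ put $\phi_v(x)=e^{\ii\alpha y(x)}$, and for a vector $q$ put $\widehat q(v)=\sum_xq(x)\phi_v(x)$. Let $a_v(x)$ equal $0$, $\beta$ or $\alpha$ according as $x<m$, $x=m$ or $x>m$. Let $\bar a_v$ be its average over positions, and let $\tilde a_v=a_v-\bar a_v$. The variance of $a_v$ is $2\gamma_v$, that is, $\|\tilde a_v\|^2=2n\gamma_v$. The rule for $y$ gives
\begin{equation}\label{phase}
\phi_v(g_tx)=\phi_v(x)\,e^{\ii\Theta_t}e^{\ii\Phi_t(x)},\qquad
\Theta_t=t\alpha+\bar a_v\sum_{s\le t}\xi_s,\qquad
\Phi_t(x)=\sum_{s<t}\xi_{s+1}\tilde a_v(g_sx).
\end{equation}
The phase $\Theta_t$ is the same for all cards. This is why $\gamma_v$ is half the variance of $a_v$, rather than half its mean square.

\begin{lemma}\label{lattice}
For $R\ge1$ let $J_R=\{v\in\mathcal L:\gamma_v\le R\gamma\}$.
\begin{enumerate}
\item[(i)] $n\gamma_v\asymp\beta^2+\kappa\alpha^2$, and $cn^{-3}\le\gamma\le Cn^{-3/2}$.
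\item[(ii)] $|J_R|\le9R$, and $\sum_{v\ne0}e^{-2\gamma_vt}\le Ce^{-2\gamma t}$ for $t\ge1/\gamma$.
\item[(iii)] If $0\ne v\in J_R$ and $R\le n^{1/10}$, the sums of $\phi_v$ over $x\le m$ and over $x>m$ are $O(n|\beta|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $\kappa n/4\le k(m-1)\le\kappa n$ together with $\beta^2\le2(\beta-\alpha)^2+2\alpha^2$ and $(\beta-\alpha)^2\le2\beta^2+2\alpha^2$. A nonzero $v$ has $|\alpha|\ge\pi/n$ or $|\beta|\ge2\pi$, so $\gamma\ge cn^{-3}$. The lattice has covolume $2\pi^2/n$, so Minkowski's theorem gives $n\gamma\le C\sqrt\kappa/n$.

In the norm $\sqrt{\gamma_v}$, the open discs of radius $\sqrt\gamma/2$ about lattice points are disjoint. Hence $|J_R|\le(2\sqrt R+1)^2$, which gives (ii).

In (iii), $\alpha$ and $\beta$ are $o(1)$, so $|\alpha|\ge\pi/n$. Both sums are geometric, and $m\alpha\equiv\beta$ and $2k\alpha\equiv-2\beta$ modulo $2\pi$. So both are $O(|\beta|/|\alpha|)$.
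\end{proof}

A card visits each position about once every $n$ steps. We need two forms of this.

\begin{lemma}\label{visits}
Given the past, the number of visits of a card to a given position during $n$ consecutive times is dominated by a geometric variable of mean $2$. In particular $\sum_{t\le u}\Pp(g_tx=x')\le C(1+u/n)$ for all $x,x'$.
\end{lemma}

\begin{proof}
After a visit, look at the next coin tossed while the card is in a position $\ge m$. If it is Tails, the card must pass through every position before returning.
\end{proof}

\begin{lemma}\label{lln}
If $X$ is a uniform card and $h$ is a real vector with sum zero, then
\[
\E\Big(\sum_{s<u}h(g_sX)\Big)^2\le C(1+u/n)\|h\|_1^2 .
\]
\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of one card. Let $H(x)$ be the expected sum of $h$ along the path from $x$, stopped just before it reaches $m$. Each position is visited at most twice on average, so $|H|\le2\|h\|_1$. We have $H-PH=h$ away from $m$, and hence also at $m$, since both sides sum to zero. So $\sum_{s<u}h(g_sX)$ equals $H(X)-H(g_uX)$ plus a martingale. Each increment of the martingale has variance
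$n^{-1}(\|H\|^2-\|PH\|^2)=n^{-1}\langle h,H+PH\rangle\le4\|h\|_1^2/n$.
\end{proof}

\section{Collisions}\label{collisions}

Let $\Lambda=\{m-1,m,n\}$ and let $\sigma$ be the $3$-cycle $(m-1,m,n)$. Then $\mathsf{TH}=\mathsf{HT}\sigma$. We say there is a \emph{collision} at an even time $s$ if $\xi_{s+1}\ne\xi_{s+2}$. The cards that collide are those in $\Lambda$ at time $s$. To \emph{reverse} the collision is to exchange its two coins. This multiplies $g_{s,s+2}$ on the right by $\sigma^{\pm1}$, and with that choice of sign we put $c_s=g_s^{-1}\sigma^{\pm1}g_s$, a $3$-cycle on the colliding cards. For even $t$, reversing the collisions at times $s_1<\dots<s_j<t$ changes $g_t$ into
\begin{equation}\label{flip}
g_t\,c_{s_j}\cdots c_{s_1},
\end{equation}
where all factors are computed from the original coins.

The \emph{pattern} $\mathcal P$ records the sums $\xi_{s+1}+\xi_{s+2}$ for even $s$. It determines $\Theta_t$ and the sign of $g_t$ for even $t$. Given $\mathcal P$, the orders of the coins within the collisions are independent fair bits. For a set $\cS$ of collisions let $Q_\cS=\prod_{s\in\cS}\frac12(1+c_s)$, with later factors on the left. For even $t$ define the doubly stochastic matrix
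\[
K_t=\E[g_t\mid\mathcal P]=g_tQ_{\{\text{collisions before }t\}} .
\]
For even $s,t$, the matrix $K_{s+t}$ is $K_s$ multiplied on the left by an independent copy of $K_t$. A \emph{block} is an interval of $N=20n$ steps. The loss of norm over one block is the positive semidefinite form
\[
\cD(q)=\|q\|^2-\E\|K_Nq\|^2=\E\|(g_N-K_N)q\|^2 .
\]

The next lemma says that the losses from the collisions in one block essentially add up. Its proof follows that of the detectability lemma in \cite{AAV}.

\begin{lemma}\label{loss}
Let $\cS$ be a possibly random set of collisions, all lying in one block. Suppose the block is chosen independently of the coins. Then for every fixed vector $q$,
\[
\E\sum_{s\in\cS}\|(1-c_s)q\|^2\le C\log^4n\,\big(\|q\|^2-\E\|Q_\cS q\|^2\big)+\ngl\,\|q\|^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{visits}, outside an event of negligible probability each card is in at most $D=\log^2n$ collisions of the block. Apply the factors of $Q_\cS$ to $q$ in order. Let $q^s$ be the vector just before factor $s$ is applied, and let $\Delta_s=\frac12\|(1-c_s)q^s\|$ be the size of the change it makes. The parallelogram law gives $\sum_s\Delta_s^2=\|q\|^2-\|Q_\cS q\|^2$. On the support of $c_s$, the vector $q^s$ differs from $q$ only through earlier collisions that share a card with $s$. Hence $\|(1-c_s)q\|\le2\sum_r\Delta_r$, where $r$ runs over the at most $3D$ collisions sharing a card with $s$, including $s$ itself. Squaring and summing gives $\sum_s\|(1-c_s)q\|^2\le36D^2\sum_s\Delta_s^2$.
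\end{proof}

When tested against something spread out, $g_t$ is close to $K_t$.

\begin{lemma}\label{variance}
For every matrix $G$ with $n$ columns, all vectors $q,h$, every even $t$ and every $u\ge n$,
\begin{align}
\E\|G(g_t-K_t)q\|^2&\le3\max_x\|G\ee_x\|^2\,\|q\|^2,\label{var1}\\
\sum_{t\le u,\ t\text{ even}}\E|\langle(g_t-K_t)q,h\rangle|^2&\le C\frac un\|q\|^2\|h\|^2.\label{var2}
\end{align}
\end{lemma}

\begin{proof}
For even $s$ let $r_s=(g_{s,s+2}-\E[g_{s,s+2}\mid\mathcal P])K_sq$. Then $(g_t-K_t)q=\sum_{s<t}g_{s+2,t}r_s$. Term $s$ has mean zero given the pattern and all the other coins, and later terms do not depend on the order within collision $s$. So the terms are uncorrelated. The vector $r_s$ is supported on $\{1,2,m+1\}$ and is independent of $g_{s+2,t}$. Also $\|r_s\|^2=\|K_sq\|^2-\|K_{s+2}q\|^2$, so $\sum_s\|r_s\|^2\le\|q\|^2$. By Cauchy--Schwarz,
\[
\E\|G(g_t-K_t)q\|^2\le\sum_{s<t}\E\|r_s\|^2\sum_{x\in\{1,2,m+1\}}\E\|Gg_{t-s-2}\ee_x\|^2 .
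\]
This gives \eqref{var1}. For \eqref{var2}, take $G=h^*$, sum over $t$, and use Lemma \ref{visits}.
\end{proof}

We now show that a vector which loses little norm is nearly a combination of slow waves.

\begin{proposition}\label{poincare}
Let $1\le R\le n^{1/10}$. For every vector $q$ there is $\psi=\sum_{v\in J_R}b_v\phi_v$ with $\sum|b_v|^2\le2\|q\|^2/n$ and
\[
\|q-\psi\|^2\le\frac{C\log^4n}{Rn\gamma}\,\cD(q)+n^{-1/4}\|q\|^2 .
\]
\end{proposition}

The idea is to view the longer of the two parts of the deck as a ring. A card that travels through the shorter part re-enters this ring with a random shift, and the law of the shift does not depend on where the card left.

\begin{proof}
Write $q_t=g_tq$, $\delta_t=|q_t(m)-q_t(n)|$ and $\cA(q)=\sum_{t\le10n}\E\delta_t^2$.

\emph{Step 1.} We claim that
\begin{equation}\label{AD}
\cA(q)\le C\log^4n\,\cD(q)+\ngl\,\|q\|^2 .
\end{equation}
A collision occurs at an even time $t$ with probability $1/2$, independently of $g_t$, and then $\|(1-c_t)q\|=\|(1-\sigma)q_t\|$. By Lemma \ref{loss} it suffices to bound $\cA(q)$ by $C\sum_{t<N,\ t\text{ even}}\E\|(1-\sigma)q_t\|^2$. For even $t$ we have $\delta_t\le\|(1-\sigma)q_t\|$ and
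\[
\delta_{t+1}\le\|(1-\sigma)q_t\|+|q_t(n)-q_t(n-1)| .
\]
If $m\ge3$, the coins (Heads, Heads) and (Tails, Heads) make $\delta_{t+2}$ equal to $|q_t(m-2)-q_t(n)|$ and $|q_t(m-2)-q_t(n-1)|$ respectively. If $m=2$, the coins (Tails, Heads) make it equal to $|q_t(n)-q_t(n-1)|$. In both cases $\E|q_t(n)-q_t(n-1)|^2\le8\E\delta_{t+2}^2$, and \eqref{AD} follows.

\emph{Step 2.} Let $n'=\max(m,k)$. We define a function $F$ on $\Z/n'\Z$, listing the values of $q$ on the longer part of the deck, and a random integer $S$, such that
\begin{equation}\label{ring}
\sum_s\E|F(s+S)-F(s)|^2\le C\cA(q)+\ngl\,\|q\|^2,\qquad
\|q\|^2\le C\sum_s|F(s)|^2+C\cA(q).
\end{equation}
Let $t_s$ be the time just before the $s$th Tails. We use repeatedly that $8n$ tosses contain $k$ Tails except with negligible probability.

Suppose first that $m\ge k$. Put $F(t)=q(m-t)$ for $0\le t<m$, and let $S$ be a sum of $k$ independent geometric variables of mean $2$. Let $\delta'_t=|q_t(m)-F(t)|$, which vanishes for $t<m$. Since $q_{t+m}(m)\in\{q_t(m),q_t(n)\}$, we have $\delta'_{t+m}\le\delta'_t+\delta_t$. As $m\ge n/2$, this gives $\sum_{t\le9n}\E\delta_t'^2\le C\cA(q)$.

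Let $t<m$. If step $t+1$ is Tails, the card in position $m$ enters the bottom part. It leaves at the $k$th subsequent Tails, say at step $t+S_t+1$, and $S_t$ has the law of $S$. Then $q_{t+S_t}(n)=F(t)$, so
\[
|F(t+S_t)-F(t)|\le\delta_{t+S_t}+\delta'_{t+S_t}.
\]
Distinct such $t$ give distinct $t+S_t$. Squaring and summing over those with $S_t\le8n$ proves the first bound in \eqref{ring}. For the second, note that for $1\le s\le k$,
\[
|q(n+1-s)|=|q_{t_s}(n)|\le\delta_{t_s}+\delta'_{t_s}+|F(t_s)| ,
\]
then square and sum on the event $t_k\le8n$.

Suppose now that $m<k$. Put $F(s)=q(n+1-s)$ for $1\le s\le k$, and let $S-1$ be binomial with parameters $m-1$ and $1/2$. For $1\le s\le k$ we have $q_{t_s}(n)=F(s)$ and $q_{t_{s+k}}(n)=q_{t_s}(m)$. The card that leaves the bottom part at the $s$th Tails is in position $m$ at time $t_s+m$. Let $S_s-1$ be the number of Tails among steps $t_s+2,\dots,t_s+m$, so $S_s$ has the law of $S$. With probability $1/2$, independently of $S_s$, the next step is Tails. In that case $t_{s+S_s}=t_s+m$, and
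\[
|F(s+S_s)-F(s)|\le\delta_{t_s+m}+\delta_{t_{s+S_s-k}}\one\{s+S_s>k\}.
\]
Distinct such $s$ give distinct $s+S_s$. Squaring and summing on the event $t_k\le8n$ proves the first bound. For the second, let $0\le t<m$. With probability $1/2$ we have $t=t_s$ for some $s\le m$, and then $|q(m-t)|\le\delta_t+|F(s)|$. Distinct $t$ give distinct $s$, so we may square and sum again.

\emph{Step 3.} Expand $F(s)=\sum_\theta b_\theta e^{\ii\theta s}$ over $\theta\in\frac{2\pi}{n'}\Z\cap(-\pi,\pi]$, so that $\sum|b_\theta|^2\le2\|q\|^2/n$. Let $\mu=c_0Rn\gamma=o(1)$, where $c_0$ is a small constant. Call $\theta$ \emph{slow} if $\E|e^{\ii\theta S}-1|^2\le\mu$. By \eqref{ring}, the other frequencies contribute at most $C\cA(q)/\mu+\ngl\|q\|^2$ to $\sum|F|^2$.

In both cases $|\E e^{\ii\theta S}|\le e^{-c\kappa\theta^2}$ and $\operatorname{Var}S\le2\kappa$. So if $\theta$ is slow, then $\kappa\theta^2\le C\mu$, and $\theta\,\E S$ is within $C\sqrt\mu$ of $2\pi\Z$. Put $\alpha_0=-\theta$ if $m\ge k$, where $\E S=2k$. Put $\alpha_0=-\theta/2$ if $m<k$, where $\E S=(m+1)/2$. Since $n'\theta\in2\pi\Z$, both $2n\alpha_0$ and $m\alpha_0$ are within $C\sqrt\mu$ of $2\pi\Z$. Hence there is $v=(\alpha,\beta)\in\mathcal L$ with $|\alpha-\alpha_0|\le C\sqrt\mu/n$ and $|\beta|\le C\sqrt\mu$. By Lemma \ref{lattice}, $n\gamma_v\le C\mu$, so $v\in J_R$ if $c_0$ is small.

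Distinct slow $\theta$ give distinct $v$. On the longer part, a unimodular multiple of $\phi_v$ agrees with $e^{\ii\theta s}$ to within $C\sqrt\mu$. Replace each slow exponential by this multiple and discard the others. The resulting $\psi$ satisfies $\sum|b_v|^2\le2\|q\|^2/n$ and
\[
\sum_{\text{longer part}}|q-\psi|^2\le C\cA(q)/\mu+C\mu R\|q\|^2 .
\]

\emph{Step 4.} Since $\Theta_N$ is determined by the pattern, \eqref{phase} gives
\[
\cD(\phi_v)\le\E\|g_N\phi_v-e^{-\ii\Theta_N}\phi_v\|^2\le\sum_x\E\Phi_N(x)^2=2nN\gamma_v .
\]
By Cauchy--Schwarz, $\cD(\psi)\le C\mu R\|q\|^2$. Now apply the second bound in \eqref{ring} to $q-\psi$, and use \eqref{AD}. Since $\mu R\le Cn^{-3/10}$, the proposition follows.
\end{proof}

\section{Movement of Two Cards}\label{two}

To find the rate at which a wave decays, we need to know that the phases $\Phi_t$ of two typical cards are nearly uncorrelated. Write $u_*=2/\gamma$.

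\begin{lemma}\label{decor}
For every $v\in\mathcal L$,
\[
\sum_{t\le u_*,\ t\text{ even}}\E\langle g_t\tilde a_v,\tilde a_v\rangle^2\le Cu_*n^{-1/10}\log^4n\,\|\tilde a_v\|^4 .
\]
\end{lemma}

\begin{proof}
Write $h=\tilde a_v$. By \eqref{var2} we may replace $g_t$ by $K_t$. Apply Proposition \ref{poincare} to $K_th$ with $R=n^{1/10}$, obtaining $\psi_t$. The sum over even $t$ of $\E\cD(K_th)$ telescopes and is at most $N\|h\|^2$. Therefore
\[
\sum_{t\le u_*,\ t\text{ even}}\E\|K_th-\psi_t\|^2\le Cu_*n^{-1/10}\log^4n\,\|h\|^2 .
\]
It remains to bound $\langle\psi_t,h\rangle$. We have $\widehat h(0)=0$. For $0\ne v'=(\alpha',\beta')\in J_R$,
\[
|\widehat h(v')|\le2|\beta|+|\alpha|\,\Big|\frac mn\sum_{x>m}\phi_{v'}(x)-\frac kn\sum_{x\le m}\phi_{v'}(x)\Big| .
\]
The last modulus is at most $\min(2\kappa,Cn|\beta'|)$ by Lemma \ref{lattice}(iii), and $|\beta'|\le Cn^{-1/5}$. Thus $|\widehat h(v')|^2\le Cn^{4/5}(\beta^2+\kappa\alpha^2)\le Cn^{4/5}\|h\|^2$. Cauchy--Schwarz over $J_R$ gives $|\langle\psi_t,h\rangle|^2\le Cn^{-1/10}\|h\|^4$.
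\end{proof}

From now on we fix
\[
R=n^{1/400},\qquad J=J_R,\qquad \cB(q)=\frac1n\sum_{v\in J}|\widehat q(v)|^2 .
\]

\begin{proposition}\label{wave}
For $v\in J$, even $u\le u_*$ and every vector $q$,
\[
\E\big|\widehat{g_uq}(v)-e^{\ii\Theta_u-\gamma_vu}\,\widehat q(v)\big|^2\le n^{1-1/50}\|q\|^2 .
\]
The same holds with $g_u$ replaced by its conditional expectation given any $\sigma$-field containing $\mathcal P$.
\end{proposition}

\begin{proof}
The last sentence follows from Jensen's inequality. Put $\zeta=e^{-\gamma_vu}$, $Z_x=e^{\ii\Phi_u(x)}$ and $\Gamma(x,x')=\E(Z_x-\zeta)(\overline{Z_{x'}}-\zeta)$. By \eqref{phase}, the left side is at most $\|q\|^2\|\Gamma\|_{\rm HS}$, where HS denotes the Hilbert--Schmidt norm. Since $|\Gamma|\le4$, it is enough to show that the average of $|\Gamma(x,x')|$ over all pairs is $o(n^{-1/25})$.

Let $X,X'$ be independent uniform cards, and write $h_s=\tilde a_v(g_sX)$ and $h'_s=\tilde a_v(g_sX')$. Lemma \ref{lln}, applied to $\tilde a_v^2-2\gamma_v$, gives
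\[
\E\Big|\sum_{s<u}h_s^2-2\gamma_vu\Big|\le Cn\gamma_v\sqrt{u_*/n}\le CRn^{-1/4}.
\]
Given the coins, $X$ and $X'$ are independent. So for $s\le s'$ we have $\E h_sh'_sh_{s'}h'_{s'}=n^{-2}\E\langle g_{s'-s}\tilde a_v,\tilde a_v\rangle^2$. Treat even and odd $s$ separately and use Lemma \ref{decor}. This gives
\[
\E\Big|\sum_{s<u}h_sh'_s\Big|\le C\gamma_vu_*n^{-1/20}\log^2n\le CRn^{-1/20}\log^2n .
\]
Also $h_s^2\le2n\gamma_v\le CRn^{-1/2}$. Apply Lemma \ref{clt} to $\Phi_u(x)$ with $V=2\gamma_vu$, and to $\Phi_u(x)-\Phi_u(x')$ with $V=4\gamma_vu$. It shows that the averages of $|\E Z_x-\zeta|$ and $|\E Z_x\overline{Z_{x'}}-\zeta^2|$ are at most $CRn^{-1/20}\log^2n=o(n^{-1/25})$. These quantities bound $\Gamma$.
\end{proof}

It follows that only the slow waves survive for a time that is still much shorter than $1/\gamma$.

\begin{corollary}\label{smooth}
If $u$ is even and $n^{-1/800}/\gamma\le u\le u_*$, then $\E\|K_uq\|^2\le16\cB(q)+n^{-1/60}\|q\|^2$.
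\end{corollary}

\begin{proof}
With $\psi$ as in Proposition \ref{poincare}, we have $\|q\|^2\le\|q\|\|q-\psi\|+|\langle q,\psi\rangle|$. Hence $\|q\|^2\le2\|q-\psi\|^2+4\cB(q)$, and so
\[
\cD(q)\ge\theta\big(\|q\|^2-8\cB(q)\big),\qquad\theta=cRn\gamma/\log^4n .
\]
Iterate this over the last $\lfloor u/N\rfloor$ blocks before time $u$. Since $(1-\theta)^{\lfloor u/N\rfloor}$ is negligible,
\[
\E\|K_uq\|^2\le\ngl\,\|q\|^2+8\max_{t\le u,\ t\text{ even}}\E\cB(K_tq).
\]
Finally, Proposition \ref{wave} gives $\E\cB(K_tq)\le2\cB(q)+2|J|n^{-1/50}\|q\|^2$.
\end{proof}

We also need to know that a card does not keep colliding with the same partner. Say that two cards \emph{meet} when both are in $\Lambda$.

\begin{lemma}\label{meet}
For $n\le u\le1/\gamma$, the expected number of times $t<u$ at which two given distinct cards meet is at most $C\sqrt{u/n}$.
\end{lemma}

\begin{proof}
Take $v$ with $\gamma_v=\gamma$, and let $\omega^2=\beta^2+\kappa\alpha^2\asymp n\gamma$. Let $Y_t\in\mathbb R/2\pi\Z$ be the argument of $\phi_v(g_tx)/\phi_v(g_tx')$, and let $|Y_t|$ be its distance from $0$. Its increments are $\xi_{t+1}\Delta_t$, where $\Delta_t=a_v(g_tx)-a_v(g_tx')$ and $|\Delta_t|\le2\omega$. Lemma \ref{visits} gives $\E\sum_{t<2u}\Delta_t^2\le C\gamma u$.

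Let $f$ be a $C^1$ function on the circle with $f''(z)=\omega^{-1}\one\{|z|\le6\omega\}-6/\pi$ almost everywhere. It exists because this expression has integral zero, and it satisfies $|f'|\le12$. The conditional mean of $f(Y_{t+1})-f(Y_t)$ is at least
$\frac12\Delta_t^2(\omega^{-1}\one\{|Y_t|\le4\omega\}-6/\pi)$.
On the other hand $\E f(Y_{2u})-f(Y_0)\le C\sqrt{\gamma u}$. Since $\gamma u\le1$,
\begin{equation}\label{local}
\E\sum_{t<2u}\one\{|Y_t|\le4\omega\}\Delta_t^2\le C\omega\sqrt{\gamma u}\le C\omega^2\sqrt{u/n}.
\end{equation}

We claim that in the $n$ steps starting from a meeting, this sum gains at least $c\omega^2$ in conditional expectation. At a meeting $|Y_t|\le2\omega$. Either then or one step later, one of the two cards is in position $m$, which contributes at least $(|\beta|-|\alpha|)_+^2$. Also, with probability at least $1/4$ the two cards reach the positions $\{1,m+1\}$ within two steps, and there $|Y|\le2|\beta|\le2\omega$. For the next $\min(k,m-1)\ge\kappa/2$ steps $|\Delta|=|\alpha|$. By Kolmogorov's inequality, $|Y|\le4\omega$ throughout these steps with probability at least $3/4$. So the expected gain is also at least $c\kappa\alpha^2$, and the claim follows.

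Select meetings greedily so that they are at least $n$ steps apart. By the claim and \eqref{local}, the expected number selected before time $u$ is at most $C\sqrt{u/n}$. By Lemma \ref{visits}, each accounts for $O(1)$ meetings in expectation.
\end{proof}

\section{Movement of One Card Given Most of the Others}\label{given}

Fix $0<\epsilon\le1/1000$. In this section constants may depend on $\epsilon$. Let
\[
M=\Big\lceil\frac{n^{-\epsilon}}{2N\gamma}\Big\rceil,\qquad\tau=2MN\sim n^{-\epsilon}/\gamma ,
\]
and let $T$ be a multiple of $\tau$ with $1/\gamma\le T\le2/\gamma$. Divide time into windows of length $\tau$. In each window, \emph{mark} one of the $M$ blocks of its second half, uniformly and independently of everything else.

Let $U$ be a set of cards. A collision is \emph{active} if it lies in a marked block and all three of its cards belong to $U$. By \eqref{flip}, reversing active collisions changes neither the trajectories of the cards outside $U$ nor the set of active collisions. Let $\cF_U$ be the $\sigma$-field that records the marks, and records the coins up to reversals of active collisions. It contains $\mathcal P$, and it grows as $U$ shrinks. For $t$ a multiple of $\tau$, define
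\[
K^U_t=\E[g_t\mid\cF_U]=g_tQ_{\{\text{active collisions before }t\}} .
\]
Then $K^U_t\one_U=\one_{g_tU}$. At such a time $t$ the process restarts, with fresh coins and marks, from the set $g_tU$. Put $\cD_U(q)=\|q\|^2-\E\|K^U_\tau q\|^2$.

Few collisions are active. But the cards in a marked block have had half a window in which to spread out, so these collisions still remove everything except the slow waves.

\begin{lemma}\label{holes}
Let $r=\eta n$ with $n^{-\epsilon/4}\le\eta\le1$. All but a negligible fraction of the sets $U$ of size $r$ have the following property. For every real vector $q$ supported on $U$,
\begin{equation}\label{holeineq}
r\|q\|^2\le C\sum_{v\in J}|\widehat q(v)|^2+C\eta^{-2}\log^4n\cdot r\,\cD_U(q).
\end{equation}
\end{lemma}

\begin{proof}
Put $u=\tau/2$ and
\[
w_0(x,y,z)=\frac1M\sum_{t<u,\ t\text{ even}}\Pp(g_t\{x,y,z\}=\Lambda),\qquad
w(x,y,z)=\E\,w_0(g_ux,g_uy,g_uz).
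\]
Define symmetric matrices by $W_0(x,y)=\sum_zw_0(x,y,z)$ and $W(x,y)=\sum_zw(x,y,z)$. By Lemma \ref{meet}, their entries are at most $CM^{-1/2}\le n^{-1/5}$. By Lemma \ref{visits}, their row sums are at most $C$. The row sums are also at least $c$: in each block, with probability at least $1/2$, a card occupies $m-1$ and $m$ at consecutive times, one of which is even.

Condition on the pattern, and then use \eqref{var1} and Corollary \ref{smooth}. This gives
\begin{align}
\langle q,Wq\rangle&=\E\langle K_uq,W_0K_uq\rangle+\E\langle(g_u-K_u)q,W_0(g_u-K_u)q\rangle\notag\\
&\le C\,\E\|K_uq\|^2+Cn^{-1/10}\|q\|^2\ \le\ C\cB(q)+Cn^{-1/60}\|q\|^2.\label{Wbound}
\end{align}

Let $W_U(x,y)=\sum_{z\in U}w(x,y,z)$ and $d_U(x)=\sum_{y,z\in U}w(x,y,z)$. Call $U$ \emph{good} if
\[
\|W_U-\eta W\|\le n^{-1/20}\quad\text{and}\quad d_U(x)\ge\eta^2\sum_yW(x,y)-n^{-1/20}\ \text{ for all }x .
\]
Suppose for the moment that $U$ contains each card independently with probability $\eta$. Adding or removing $y$ changes $d_U(x)$ by at most $2W(x,y)$, and $\sum_yW(x,y)^2\le Cn^{-1/5}$. Writing $W^z=w(\cdot,\cdot,z)$, we have $W_U-\eta W=\sum_z(\one_U(z)-\eta)W^z$. The matrix $\sum_z(W^z)^2$ is symmetric with nonnegative entries and row sums at most $Cn^{-1/5}$. By Theorem \ref{conc}, $U$ fails to be good with negligible probability. This remains true after conditioning on $|U|=r$, an event of probability at least $1/(n+1)$.

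For good $U$ and $q$ supported on $U$, summing over the active collisions of the first window gives
\begin{align*}
\E\sum_{s\text{ active}}\|(1-c_s)q\|^2&=\frac14\sum_{x,y,z\in U}w(x,y,z)(q(x)-q(y))^2\\
&=\frac12\Big(\sum_xd_U(x)q(x)^2-\langle q,W_Uq\rangle\Big)\ \ge\ c\eta^2\|q\|^2-C\eta\cB(q).
\end{align*}
Here we used \eqref{Wbound} and $n^{-1/60}=o(\eta^2)$. Lemma \ref{loss} now gives \eqref{holeineq}.
\end{proof}

The next proposition is the main estimate of the paper. The quantity $\chi_i$ in it is the $\chi^2$ distance between the law of one card, given $\cF_U$, and the uniform law on the positions available to it.

\begin{proposition}\label{onecard}
Let $U$ be a uniform set of $r\ge n^{1-\epsilon/4}$ cards and let $x$ be uniform in $U$, both independent of the coins and marks. Put $q_t=K^U_t(\ee_x-r^{-1}\one_U)$ and $\chi_i=r\|q_{iT}\|^2$. There are constants $i_0$ and $C$ such that for $i_0\le i\le\log n$,
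\[
\E\big(\chi_i-Ce^{-2\gamma iT}\big)_+\le Cn^{-\epsilon/3}e^{-2\gamma iT}.
\]
\end{proposition}

\begin{proof}
Write $\delta=n^{-\epsilon/3}$ and $\eta=r/n$, and let $I_i$ be the set of multiples of $\tau$ in $[iT,(i+1)T)$. The set $g_tU$ is uniformly distributed and supports $q_t$. The norm $\|q_t\|$ is at most $1$ and is nonincreasing. Moreover
$\sum_{t\in I_i}\E\cD_{g_tU}(q_t)\le\E\|q_{iT}\|^2$ and $|I_i|\ge cn^{\epsilon}$.
Averaging \eqref{holeineq} over $t\in I_i$ therefore gives
\begin{equation}\label{rec}
\chi_{i+1}\le\frac C{|I_i|}\sum_{t\in I_i}\sum_{v\in J}|\widehat{q_t}(v)|^2+Y_i,
\qquad Y_i\ge0,\quad\E Y_i\le\delta\,\E\chi_i+n^{-10}.
\end{equation}
We always have $|\widehat{q_t}(v)|\le\|q_t\|_1\le2$ and $\widehat{q_t}(0)=0$. Since $\chi_0\le n$, it follows that $\E\chi_i\le CR$ for all $i\ge i_1:=\lceil3/\epsilon\rceil$.

Put $E_i=e^{2\gamma iT}\E\chi_i$ and $E_i^*=\max_{i_1\le j\le i}E_j$. Let $i_1\le i\le\log n$, $t\in I_i$ and $0\ne v\in J$. Apply Proposition \ref{wave} on each of the intervals $[jT,(j+1)T]$ with $i_1\le j<i$, and on $[iT,t]$. The error made on the interval starting at $jT$ has second moment at most $n^{-1/50}\eta^{-1}\E\chi_j$, and it subsequently decays at rate $\gamma_v\ge\gamma$. Hence
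\[
|\widehat{q_t}(v)|\le2e^{-\gamma_v(t-i_1T)}+Z_{t,v},\qquad
\E Z_{t,v}^2\le Cn^{-1/50}\eta^{-1}\log^2n\;e^{-2\gamma t}E_i^* .
\]
Insert this in \eqref{rec} and use Lemma \ref{lattice}(ii). For $i_1<i\le\log n$ we obtain
\begin{equation}\label{rec2}
e^{2\gamma(i+1)T}\chi_{i+1}\le C+Y_i',\qquad Y_i'\ge0,\quad
\E Y_i'\le C\delta E_i+n^{-1/100}E_i^*+n^{-5}.
\end{equation}
Since $E_{i_1},E_{i_1+1}\le CR$, induction gives $E_i^*\le CR$ throughout this range. Consequently $\E Y_i'\le C\delta E_i+\delta$ and $E_{i+1}\le C+C\delta E_i$. So $E_i\le C$ for $i\ge2i_1+1$, and then \eqref{rec2} proves the proposition with $i_0=2i_1+2$.
\end{proof}

\begin{corollary}\label{full}
\begin{enumerate}
\item[(i)] If $q$ has sum zero and $t\le(\log n)/\gamma$ is even, then $\E\|K_tq\|^2\le Ce^{-2\gamma t}\|q\|^2$.
\item[(ii)] There is a constant $i$ such that, with probability $1-o(1)$, the set $\cS$ of all collisions in marked blocks before time $iT$ satisfies $\|Q_\cS-\Pi\|\le1/2$.
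\end{enumerate}
\end{corollary}

\begin{proof}
Let $U$ be the whole deck. Then $\|K^U_{iT}-\Pi\|_{\rm HS}^2=\|Q_\cS-\Pi\|_{\rm HS}^2$ is the average of $\chi_i$ over $x$. Markov's inequality and Proposition \ref{onecard} give (ii). For (i), use $K_{iT}=\E[K^U_{iT}\mid\mathcal P]$, Jensen's inequality and the monotonicity of $\|K_tq\|$. For $t<i_0T$ the bound is trivial.
\end{proof}

\section{Mixing of the Whole Deck}\label{whole}

In this section, norms of functions on $S_n$ are taken under the uniform probability measure. Given a partition of the cards into sets $V_1,\dots,V_L$ and a function $f$ on $S_n$, let $f_l$ be the conditional expectation of $f$ given the positions of the cards outside $V_l$. Take $L=\lceil n^{1/5000}\rceil$.

We first show that the cards outside any one $V_l$ are mixed at the right time.

\begin{proposition}\label{head}
Take $\epsilon=1/1000$ in Section \ref{given}, and let $t=iT$ with $i_0\le i\le\log n$. There are a partition $V_1,\dots,V_L$ and an event $\mathcal E$ of probability $1-o(1)$ with the following property. For each possible value $\varsigma$ of $\operatorname{sgn}g_t$, the function
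\[
f(g)=n!\,\Pp(g_t=g,\ \mathcal E\mid\operatorname{sgn}g_t=\varsigma)
\]
satisfies $\|f_l\|_2^2\le e^b$ for all $l$, where $b=Cne^{-2\gamma t}$.
\end{proposition}

\begin{proof}
Choose a uniform partition into sets whose sizes differ by at most one. For a given $l$, list the cards outside $V_l$ in a uniform order $x_1,\dots,x_a$. Let $U_j$ be the complement of $\{x_1,\dots,x_{j-1}\}$. Let $p_j$ be the law of $g_tx_j$ given $\cF_{U_j}$, and put $\chi^{(j)}=|U_j|\,\|p_j\|^2-1$. Proposition \ref{onecard} applies to each pair $(U_j,x_j)$, because $|U_j|\ge n^{1-1/4000}$. By Markov's inequality, $\sum_j\chi^{(j)}\le b$ except with probability $Cn^{-1/3000}$. Let $\mathcal E$ be the event that this holds for all $l$. Since $Ln^{-1/3000}\to0$, we can fix the partition and the orders so that $\Pp(\mathcal E)=1-o(1)$.

Fix $l$, and let $F\ge0$ be a function of $a$ distinct positions. Let $F_j(y_1,\dots,y_j)$ be its $L^2$ norm when the remaining positions are chosen uniformly. Write $Y_j=g_tx_j$. By Cauchy--Schwarz,
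\[
\E[F_j(Y_1,\dots,Y_j)\mid\cF_{U_j}]\le(1+\chi^{(j)})^{1/2}F_{j-1}(Y_1,\dots,Y_{j-1}).
\]
So $F_j(Y_1,\dots,Y_j)\prod_{j'\le j}(1+\chi^{(j')})^{-1/2}$ is a supermartingale for the filtration $(\cF_{U_{j+1}})_j$. The sign of $g_t$ is $\cF_{U_1}$-measurable. Hence
\[
\E[F(Y_1,\dots,Y_a)\one_{\mathcal E}\mid\operatorname{sgn}g_t]\le e^{b/2}\|F\|_2 ,
\]
and by duality $\|f_l\|_2\le e^{b/2}$.
\end{proof}

Whatever information remains involves many cards at once, and we now show that such information is destroyed quickly. For a partition $\lambda$ of $n$, let $\rho_\lambda$ be the corresponding irreducible unitary representation, and let $\lambda'$ be the conjugate partition. The \emph{level} of $\lambda$ is $n-\lambda_1$. For a law $\nu$ on $S_n$ write $\widehat\nu(\lambda)=\sum_g\nu(g)\rho_\lambda(g)$.

\begin{proposition}\label{tail}
There is a time $t_1\le C/\gamma$ at which the law of $g_{t_1}$ is a mixture of laws $\nu$, each supported on one coset of $A_n$, with the following property. Outside a part of the mixture of weight $o(1)$,
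\[
\|\widehat\nu(\lambda)\|^2\le\exp(-dn^{-1/10000})
\]
for every $\lambda$ with $\lambda_1\ge\lambda_1'$, where $d$ is the level of $\lambda$.
\end{proposition}

\begin{proof}
Use Section \ref{given} with a small absolute constant $\epsilon$, and take $t_1=iT$ and $\cS$ from Corollary \ref{full}(ii). There are $O(n^\epsilon)$ marked blocks before $t_1$. So by Lemma \ref{visits}, with probability $1-o(1)$ every card is in at most $D=n^{2\epsilon}$ collisions of $\cS$.

Reverse each collision of $\cS$ independently with probability $p=10^{-4}D^{-2}$. This does not change the law of the coins. Let $\nu$ be the law of the resulting permutation, given the marks and the original coins. By \eqref{flip},
\[
\widehat\nu(\lambda)=\rho_\lambda(g_{t_1})\prod_{s\in\cS}\big(1-p+p\rho_\lambda(c_s)\big).
\]
With probability $1-o(1)$, Theorems \ref{compare} and \ref{product} give $\|\widehat\nu(\lambda)\|^2\le\exp(-dD^{-C_1})$ for all such $\lambda$, with $C_1$ absolute. Choose $\epsilon\le1/1000$ with $2\epsilon C_1\le1/10000$.
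\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Upper bound.} Take $t_1$ from Proposition \ref{tail}. Let $t$ be the largest multiple of $T$, as in Proposition \ref{head}, with $t+t_1\le(\log n+s)/(2\gamma)$. Then $b\le Ce^{-s}$. We may assume $b\le1$, since otherwise the bound is trivial.

Condition on the sign of $g_t$, each possible value of which has probability at least $1/2$. The function $f$ of Proposition \ref{head} then has mean $\bar f=1-o(1)$, and it is within $o(1)$ in $L^1$ of the conditional density of $g_t$. Condition also on a law $\nu$ for $g_{t,t+t_1}$ that satisfies the bound of Proposition \ref{tail}.

Write $f^\lambda$ for the $\lambda$-isotypic component of $f$. Theorem \ref{blocks} gives
\[
\sum_{1\le n-\lambda_1\le L/2}\|f^\lambda\|_2^2\le2(e^b-\bar f^{\,2}),\qquad
\sum_{n-\lambda_1=d}\|f^\lambda\|_2^2\le Le^bn^{2d/L}.
\]
The function $\nu*f$ is supported on one coset of $A_n$. So its $\lambda$ and $\lambda'$ components have equal norms. Its trivial and sign components add up to $\bar fh$, where $h$ is the density of the uniform law on that coset. Therefore
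\[
\|\nu*f-\bar fh\|_2^2\le4(e^b-\bar f^{\,2})+2Le^b\sum_{d>L/2}\exp\Big(\frac{2d\log n}L-dn^{-1/10000}\Big)\le Cb+o(1).
\]
Finally, the sign of $g_{t+t_1}$ has the same law as it has under $\mathcal U_{t+t_1}$. Averaging over the conditioning gives $\dtv(t+t_1)\le Ce^{-s/2}+o(1)$.

\emph{Lower bound.} Take $v$ with $\gamma_v=\gamma$, and let $q=(1-\Pi)\overline{\phi_v}$. By Lemma \ref{lattice}(iii), $\widehat q(v)=\|q\|^2=(1-o(1))n$. Let $t$ be the least even integer that is at least $(\log n-s)/(2\gamma)$. Cut $[0,t]$ into at most $\log n$ intervals of even length at most $u_*$. Apply Proposition \ref{wave} on each, and bound the errors using Corollary \ref{full}(i). This gives
\[
\E\big|e^{\gamma t-\ii\Theta_t}\widehat{K_tq}(v)-\widehat q(v)\big|^2\le Cn^{2-1/50}\log^2n .
\]
So $|\widehat{K_tq}(v)|\ge\frac12ne^{-\gamma t}$ with probability $1-o(1)$. By \eqref{var1}, $\E|\widehat{g_tq}(v)-\widehat{K_tq}(v)|^2\le3n$.

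If instead $g$ has law $\mathcal U_t$, then the positions of any two cards form a uniform pair of distinct positions. Hence $\E|\widehat{gq}(v)|^2\le\|q\|^2\|\phi_v\|^2/(n-1)\le2n$. By Chebyshev's inequality, the event $|\widehat{gq}(v)|\ge\frac14ne^{-\gamma t}$ has probability at least $1-Ce^{-s}-o(1)$ under the shuffle, and at most $Ce^{-s}$ under $\mathcal U_t$.
\end{proof}

It remains to compare $\gamma$ with the quantities in \cite{APW} and \cite{BMO}.

\begin{proof}[Proof of Corollary \ref{cases}]
In our notation, Theorem 4 of \cite{APW} states that, uniformly in $m$,
\[
1/\trel\sim\gamma^{(1)}:=\min_{v\ne0}\frac{\beta^2+k\alpha^2}{2n}.
\]
The quantity being minimized is half the mean square of $a_v$. As $a_v$ is supported on at most $k+1$ positions, Cauchy--Schwarz gives $\frac{m-1}n\gamma^{(1)}\le\gamma\le\gamma^{(1)}$. This proves the first part of (a).

For the second part, let $\gamma_v=\gamma$, $n_1=2n-m+1$ and $\theta=\alpha+(\beta-\alpha)/n_1$. Then $n_1\theta\in2\pi\Z$ and $0<|\theta|\le C\sqrt\gamma$, and $m\theta$ is within $C\sqrt{n\gamma}$ of $2\pi\Z$. The character $z\mapsto e^{\ii\theta z}$ of $\Z/n_1\Z$ is nontrivial, so its real part is nonpositive at some $z$. If $z\equiv a+bm$, then $\pi/2\le C\sqrt\gamma\,(|a|+|b|\sqrt n)$. Thus $1/\gamma\le C\ell_{\max}^2$.

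For (b), write $\alpha=\pi j'/n$, so that $n\gamma_v\asymp\beta^2+j'^2/n$. If $\rho$ is badly approximable, then $|\beta|\ge cn^{-1/4}$ whenever $v\ne0$ and $|j'|\le n^{1/4}$. Hence $\gamma\asymp n^{-3/2}$. If $\rho$ is rational, the choice $j'=j$ gives $\gamma=O(n^{-2})$. A minimizer therefore has $j'$ bounded and $\beta=o(1)$, which forces $j'\rho\in2\Z$ and $\beta=O(1/n)$. So $\gamma\sim\pi^2j^2\rho(1-\rho)/(2n^2)$.

For (c), the choice $v=(\pi/n,\pi m/n)$ gives $\gamma\le Cm^2/n^3=o(n^{-2})$, while $\gamma^{(1)}\ge cn^{-2}$.
\end{proof}

\appendix
\section{Appendix}

We begin with a standard estimate for martingales and two published concentration inequalities.

\begin{lemma}\label{clt}
Let $\xi_s$ be independent fair signs, let $h_s$ be predictable with $|h_s|\le\varepsilon\le1$, and let $V\ge0$. Then
\[
\Big|\E\exp\Big(\ii\sum_{s\le u}\xi_sh_s\Big)-e^{-V/2}\Big|\le C\,\E\Big|\sum_{s\le u}h_s^2-V\Big|+C\varepsilon^2(1+V).
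\]
\end{lemma}

\begin{proof}
Let $H_s=\sum_{j\le s}h_j^2$ and $Z_s=\exp(\ii\sum_{j\le s}\xi_jh_j-\frac12(V-H_s)_+)$. Then $Z_0=e^{-V/2}$, and $Z_u$ is within $(V-H_u)_+$ of the exponential in the statement. The conditional mean of $Z_s-Z_{s-1}$ is $O(h_s^4)$ if $H_s\le V$, and $O(h_s^2)$ otherwise. These bounds sum to $O(\varepsilon^2V+\varepsilon^2+(H_u-V)_+)$.
\end{proof}

\begin{theorem}\label{conc}
\begin{enumerate}
\item[(i)] \cite{McD} If $f$ is a function of independent variables, and changing the $j$th variable changes $f$ by at most $b_j$, then $\Pp(f\le\E f-t)\le\exp(-2t^2/\sum b_j^2)$.
\item[(ii)] \cite[Theorem 1.3]{Tro} Let $X_j$ be independent symmetric $n\times n$ matrices with mean zero, and suppose $X_j^2\preceq A_j^2$ for fixed symmetric $A_j$. Then $\Pp(\|\sum X_j\|\ge t)\le2n\exp(-t^2/(8\|\sum A_j^2\|))$.
\end{enumerate}
\end{theorem}

In the next two theorems, $c_1,\dots,c_j$ are $3$-cycles in $S_n$, and each point is moved by at most $D$ of them. The first is an application of the comparison method of \cite{DSC}.

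\begin{theorem}\label{compare}
Let $n$ be large and $D\ge\log n$. Suppose that $Q=\frac{1+c_j}2\cdots\frac{1+c_1}2$ satisfies $\|Q-\Pi\|\le1/2$ on $\mathbb C^n$. If $\lambda_1=n-d\ge\lambda_1'$, then for every vector $z$ of $\rho_\lambda$,
\[
\sum_s\|(1-\rho_\lambda(c_s))z\|^2\ge D^{-C}d\,\|z\|^2 .
\]
\end{theorem}

\begin{proof}
Let $S$ be a set of at most $n/2$ points. Then $\langle\one_S,(1-Q)\one_S\rangle\ge|S|/4$. By telescoping, $\|(1-Q)\one_S\|_1\le\frac12\sum_s\|(1-c_s)\one_S\|_1$. So at least $|S|/4$ of the cycles meet both $S$ and its complement.

Consider the lazy symmetric walk that moves from $x$ to $y\ne x$ with probability $1/(4D)$ times the number of cycles containing both. Its bottleneck ratio is at least $1/(8D)$. By Cheeger's inequality \cite{LP}, its spectral gap is at least $1/(128D^2)$. So after $r=\lceil256D^2\log n\rceil$ steps, every transition probability is at least $1/(2n)$.

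Write $|g|=\|(1-\rho_\lambda(g))z\|$, which is subadditive and satisfies $|g^{-1}|=|g|$. Given a $3$-cycle $(x,x',x'')$, sample $r$-step bridges of the walk from $x$ to $x'$ and from $x'$ to $x''$. Let $\cS$ index the cycles that meet either bridge, and let $V$ be the union of their supports. Then $|V|\le6(r+1)D$. These cycles generate a transitive group on $V$, and a transitive group generated by $3$-cycles is the alternating group. So $(x,x',x'')$ is conjugate in this group to a generator or its inverse. There are fewer than $|V|^3$ three-cycles on $V$, so a shortest conjugating word has length less than $|V|^3$. Hence
\[
|(x,x',x'')|^2\le4|V|^6\sum_{s\in\cS}|c_s|^2 .
\]
Summed over all pairs of endpoints, the probability that a bridge visits a given point is at most $2n(r+1)$. Taking expectations and summing over all $3$-cycles $c$ therefore gives $\sum_c|c|^2\le n^2D^C\sum_s|c_s|^2$.

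The sum of all $3$-cycles acts in $\rho_\lambda$ as the scalar $\sum_\square\operatorname{cont}(\square)^2-\binom n2$, where the content of a box is its column minus its row. This follows by summing the squares of the Jucys--Murphy elements, whose eigenvalues are the contents \cite{Mur}. Thus
\[
\sum_c|c|^2=2\Big(\sum_{i<n}i^2-\sum_\square\operatorname{cont}(\square)^2\Big)\|z\|^2 .
\]
The first row contributes $\sum_{i<n-d}i^2$ to the sum over boxes. The other $d$ boxes have contents of absolute value at most $\min(d,n-d-1)$. So the bracket is at least $dn^2/3$ if $d\le n/3$, and at least $\sum_{i\le d}i^2\ge dn^2/27$ otherwise.
\end{proof}

The detectability lemma \cite{AAV} bounds an ordered product of local projections by a negative power of the least eigenvalue of the associated sum. For factors close to the identity we need an exponential bound. The proof uses a commutator expansion of the kind found in \cite{AKL}.

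\begin{theorem}\label{product}
Let $\rho$ be a unitary representation of $S_n$, and put $X_s=1-\rho(c_s)$. Suppose $\sum_s\|X_sz\|^2\ge\mu\|z\|^2$ for all $z$. Then for $p=10^{-4}D^{-2}$,
\[
\|(1-pX_j)\cdots(1-pX_1)\|^2\le e^{-p\mu/2}.
\]
\end{theorem}

\begin{proof}
For $0\le u\le p$ let $G(u)=(1-uX_j)\cdots(1-uX_1)$, and let $G_s$ be the product of the factors with index greater than $s$. Put $Y_s=X_s(1-uX_s)^{-1}$. Then $G'=-HG$, where $H=\sum_sG_sY_sG_s^{-1}$. It suffices to prove
\begin{equation}\label{accretive}
\operatorname{Re}\langle z,Hz\rangle\ge\tfrac14\sum_s\|X_sz\|^2
\end{equation}
for all $z$, since this gives $\frac d{du}\|Gz\|^2\le-\frac\mu2\|Gz\|^2$.

Conjugation by $1-uX_r$ sends an operator $Z$ to $Z+\Delta_rZ$, where
\[
\Delta_rZ=-uX_rZ+uZY_r-u^2X_rZY_r .
\]
This vanishes if $Z$ commutes with $X_r$. Hence
\[
H=\sum_{l\ge0}\ \sum_{s<r_1<\dots<r_l}\Delta_{r_l}\cdots\Delta_{r_1}Y_s .
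\]
A term vanishes unless $I=\{s,r_1,\dots,r_l\}$ is connected in the graph that joins intersecting cycles. This graph has degree at most $3D$. By encoding a traversal of a spanning tree, we see that each index lies in at most $(3D)^{2l}$ connected sets of size $l+1$.

The operators $X_a$ and $Y_a$ are normal and have norm at most $4$, and $\|Y_az\|\le2\|X_az\|$. For $l=0$, the identity $Y_s=X_s+uX_sY_s$ gives $\operatorname{Re}\langle z,Y_sz\rangle\ge(\frac12-2u)\|X_sz\|^2$. For $l\ge1$, a term is a sum of $3^l$ words in the $X_a$ and $Y_a$ with $a\in I$. Each word has a coefficient of modulus at most $u^l$ and has between $2$ and $2l+1$ letters. Letting the first and last letters act on $z$, we find that the term contributes at most $(48u)^l\sum_{a\in I}\|X_az\|^2$ in modulus. Since $2u+\sum_{l\ge1}(432uD^2)^l<1/4$, we obtain \eqref{accretive}.
\end{proof}

The last theorem is a version of the block argument of \cite{OAI}. It is organized by level rather than by dimension, so that the number of blocks can grow with $n$. We use the notation of Section \ref{whole}, with $L$ arbitrary.

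\begin{theorem}\label{blocks}
Let $f\ge0$ be a function on $S_n$ with mean $\bar f$, and suppose $\|f_l\|_2^2\le B$ for $l=1,\dots,L$. Then for every $d$,
\[
\sum_{n-\lambda_1\le d}\|f^\lambda\|_2^2\le LBn^{2d/L},\qquad\text{and}\qquad
\sum_{1\le n-\lambda_1\le L/2}\|f^\lambda\|_2^2\le2(B-\bar f^{\,2}).
\]
\end{theorem}

\begin{proof}
By Young's rule \cite{Sag}, the irreducible constituents of the $S_a$-module $(\mathbb C^a)^{\otimes e}$ are exactly those of level at most $e$. Let $H_l$ be the symmetric group on $V_l$. Let $P_l^e$ be the central idempotent of its group algebra that projects onto levels at most $e$. These idempotents commute with one another.

A basis vector of $(\mathbb C^n)^{\otimes d}$ with at most $e$ coordinates in $V_l$ is fixed by $P_l^e$. So this module is annihilated by $\prod_l(1-P_l^{\lfloor d/L\rfloor})$, and also by any product of $d+1$ distinct factors $1-P_l^0$. Hence, in every irreducible representation of $S_n$ of level at most $d$,
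\begin{equation}\label{cover}
\sum_lP_l^{\lfloor d/L\rfloor}\succeq1,\qquad\sum_lP_l^0\succeq L-d .
\end{equation}

Let $S_n$ act on functions by right translation, so that $P_l^0f=f_l$. The second inequality in \eqref{cover}, applied to $f-\bar f$ with $d=\lfloor L/2\rfloor$, gives the second claim.

On a coset $gH_l$, the function $f$ is nonnegative with mean $f_l(g)$. So its Fourier transform at an irreducible representation of $H_l$ of dimension $\Delta$ has operator norm at most $f_l(g)$. The corresponding component therefore has mean square at most $\Delta^2f_l(g)^2$ on that coset. The dimensions $\Delta$ of level at most $e$ sum to at most $n^e$. Thus $\|P_l^ef\|_2^2\le n^{2e}B$, and the first inequality in \eqref{cover} gives the first claim.
\end{proof}

\end{document}
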